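# Sharp global well-posedness of the cubic Schrödinger equation on the half-line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing and defocusing cubic NLS on the half-line, with a nonhomogeneous Dirichlet condition, are globally well-posed for data in $H^s(\mathbb R_+)\times H^{(2s+1)/4}_{\rm loc}$ whenever $-\frac12<s<\frac12$. The threshold $-\frac12$ is sharp. Local well-posedness was previously known for $s\ge0$, and global well-posedness for $s\ge1$. The proof applies the global relation of the Fokas method directly to rough solutions of the nonlinear problem.

## 1. Introduction

Let $\sigma=\pm1$. We study
$$iq_t+q_{xx}=2\sigma|q|^2q\quad(x>0,\ 0<t<T),\qquad q(x,0)=q_0(x),\quad q(0,t)=g(t).\tag{1.1}$$
Put
$$\omega=s+\tfrac12,\qquad a=\tfrac\omega2=\tfrac{2s+1}4,\qquad \mathcal D^s=H^s(\mathbb R_+)\times H^a(0,T).$$
The exponent $a$ is the sharp time regularity of traces of free $H^s$ waves.

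A *classical solution* is a solution in $C([0,T];H^2)\cap C^1([0,T];L^2)$. Carroll and Bu [CB] proved that a unique one exists, for every $T$, if $q_0\in H^2$, $g\in C^2$ and $q_0(0)=g(0)$. This covers the *test data* $C_c^\infty(0,\infty)\times C_c^\infty(0,T)$, which are dense in $\mathcal D^s$ for $|s|<\frac12$.

### Previous results

- Holmer [Ho] proved local well-posedness in $\mathcal D^s$ down to $s=0$. See also [BSZ, ET, FHM].
- Bona, Sun and Zhang [BSZ] and Erdoğan and Tzirakis [ET] proved global well-posedness for $1\le s<\frac52$, $s\ne\frac32$, with $g$ at least in $H^1$.
- Fan, Li and Liu [FLL] recently obtained global solutions for $0\le s<1$. Their result requires a nonlinearity $|q|^pq$ with $p\le1$, which excludes (1.1).
- On the whole line, Harrop-Griffiths, Killip and Vişan [HKV] proved global well-posedness for all $s>-\frac12$ by the method of commuting flows. By odd reflection this covers (1.1) with $g=0$.

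For general $g$, I know of no earlier global result below $H^1$, and of no well-posedness result below $L^2$.

### New results

For $f\in H^s(\mathbb R_+)$, $s>-\frac12$, and large $\lambda$ in the sector $\Sigma=\{|\arg\lambda|\le\pi/3\}$, the equation
$$m_x=\lambda m-f+\sigma\bar fm^2\tag{1.2}$$
has a small decaying solution $m(x,\lambda;f)$, constructed in Section 3. We call $m(0,\lambda;f)$ the *Weyl function* of $f$. It is a nonlinear version of the Laplace transform $\tilde f(\lambda)=\int_0^\infty e^{-\lambda x}f\,dx$.

**Definition.** A pair $(q,n)\in C([0,T];H^s(\mathbb R_+))\times H^{a-1/2}(0,T)$ is a *Weyl solution* of (1.1) if $q(0)=q_0$ and the following holds for all large $\lambda\in\Sigma$. The function $w(t,\lambda)=m(0,\lambda;q(t))$ belongs to $H^{a+1/2}(0,T)$ and satisfies the *global relation*
$$w_t=i\big[\lambda^2w-(\lambda g+n)-2\sigma|g|^2w+\sigma(\lambda\bar g-\bar n)w^2\big].\tag{G}$$

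Classical solutions are Weyl solutions with $n=q_x(0,\cdot)$ (Lemma 6).

**Theorem 1.** *Let $-\frac12<s<0$ and $T>0$. For every $(q_0,g)\in\mathcal D^s$ there is exactly one Weyl solution. The map*
$$\mathcal D^s\ni(q_0,g)\mapsto(q,n)\in C([0,T];H^s(\mathbb R_+))\times H^{a-1/2}(0,T)$$
*is continuous and takes bounded sets to bounded sets. In particular, it is the unique continuous extension of the classical solution map.*

Thus $q$ is also the unique mild solution in the sense of [Ho, BSZ], that is, the unique limit of classical solutions. We do not claim that $|q|^2q$ is a distribution when $s<0$.

**Theorem 2.** *Let $0\le s<\frac12$ and $T>0$. The classical solution map extends to a map $\mathcal D^s\to C([0,T];H^s(\mathbb R_+))\cap L^6_{t,x}$ that is Lipschitz on bounded sets.*

**Proposition 3.** *If $s\le-\frac12$, the classical solution map is discontinuous at $0$ as a map $\mathcal D^s\to C([0,T];H^s(\mathbb R_+))$.*

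### Method

Like Alkın, Mantzavinos and Özsarı [AMÖ], we use the Fokas method. They define rough solutions through Fokas's global relation. They move the contour away from the region where analyticity fails, and then eliminate the unknown boundary values using the symmetries of the dispersion relation.

In [AMÖ] this is done for a linear equation and followed by a contraction argument. Below $L^2$ the NLS flow is not uniformly continuous even on the line [KPV, CCT], so we work with the nonlinear relation (G) itself. There are two main steps.

1. For non-real $\lambda$, the relation (G) shows that the boundary flux of a conservation law controls $n$ (Section 4).
2. A contour integral and the symmetry $\lambda\mapsto-\lambda$ show that (G) determines $n$ (Section 5).

For smooth solutions, the nonlinear global relation is studied in [BFS, FIS, FL] and the evolution of Weyl functions in [Sa]. Integrating conservation laws in the spectral parameter comes from [KT, KVZ]. The use of equicontinuity and tightness follows [HKV]. Lemma 5 adapts Bennewitz's proof [Be] of the Borg–Marchenko theorem.

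## 2. ODEs with rough coefficients

The Fourier transform is unitary, with $\widehat{f'}=i\xi\hat f$. We write
$$\|f\|_{r,\mu}^2=\int(\mu^2+\xi^2)^r|\hat f|^2d\xi .$$
We use two standard facts.

- For $|r|<\frac12$, multiplication by the indicator of an interval is bounded in this norm, uniformly in $\mu$ and the interval. It is strongly continuous in the endpoints. We therefore always extend $q(t)$, $g$ and $n$ by zero.
- For $r'>\frac12$, the space $H^{r'}$ multiplies $H^r$ whenever $|r|\le r'$.

In Sections 2–6 we fix $s\in(-\frac12,0)$ and $\gamma$ with
$$\tfrac{1-\omega}2<\gamma<\tfrac12.\tag{2.1}$$
Then $H^s\subset H^{a-1/2}\subset H^{-\gamma}$. Unless stated otherwise, implicit constants depend only on $s$ and $\gamma$.

For an interval $J$ of length at most $1$, set
$$\|f\|_{Y(J)}=\|1_Jf\|_{H^{-\gamma}},\qquad\|y\|_{X(J)}=\sup_J|y|+\|y'\|_{Y(J)}.$$
Extending $y$ by constants and cutting off gives a function with $H^{1-\gamma}$ norm $\lesssim\|y\|_{X(J)}$. Hence $\|yf\|_{Y(J)}\lesssim\|y\|_{X(J)}\|f\|_{Y(J)}$, and $X(J)$ is an algebra. The product and chain rules hold by density. Moreover, $|\int_{J'}f|\lesssim\|f\|_{Y(J)}$ for intervals $J'\subset J$, and $L^p(J)\subset Y(J)$ if $\frac1p\le\frac12+\gamma$.

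Let $I=[0,T]$ or $[0,\infty)$, let $\mu\ge1$, and put $J_k=\mu I\cap[k,k+1]$. Define
$$\|y\|_{X^p_\mu}=\big\|\,\|y(\cdot/\mu)\|_{X(J_k)}\big\|_{\ell^p_k},\qquad\|f\|_{Y^p_\mu}=\big\|\,\|\mu^{-1}f(\cdot/\mu)\|_{Y(J_k)}\big\|_{\ell^p_k}.$$
These norms decrease as $p$ increases. The products $X\cdot X\subset X$ and $X\cdot Y\subset Y$ obey Hölder's rule in the exponent $p$. We also have
$$\sup_t\Big|\int_0^tf\Big|\lesssim\|f\|_{Y^1_\mu},\qquad\|y\|_{L^p}\le\mu^{-1/p}\|y\|_{X^p_\mu}.\tag{2.2}$$
The localization property of Sobolev norms gives
$$\|f\|_{Y^2_\mu}\approx\mu^{\gamma-1/2}\|f\|_{-\gamma,\mu}\le\mu^{-r-1/2}\|f\|_{r,\mu}\qquad(r\ge-\gamma).\tag{2.3}$$
In particular $X^2_\mu=H^{1-\gamma}(I)$. For $\rho\ge\kappa\ge1$ we obtain
$$\|f\|_{Y^2_\rho}\lesssim\rho^{-\omega}\|f\|_{s,\kappa},\qquad\|n\|_{Y^2_{\rho^2}}\lesssim\rho^{-\omega}\|n\|_{a-1/2,\kappa^2},\qquad\|\rho g\|_{Y^2_{\rho^2}}\lesssim\|g\|_{L^2}.\tag{2.4}$$
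The last bound does not decay in $\rho$, so we also need
$$\|\rho g\|_{Y^4_{\rho^2}}+\big\||g|^2\big\|_{Y^2_{\rho^2}}^{1/2}\lesssim\rho^{-\omega}\|g\|_{a,\kappa^2}.\tag{2.5}$$
To prove this, let $\frac1{p_0}=\frac12-a$. Then $p_0<4$ and $\frac2{p_0}<\frac12+\gamma$. So the left side is $\lesssim\|\rho^{-1}g(\cdot/\rho^2)\|_{L^{p_0}}=\rho^{-\omega}\|g\|_{L^{p_0}}$, and Sobolev embedding gives (2.5). Sobolev embedding also shows that $g\mapsto|g|^2$ is continuous from $H^a(0,T)$ to $H^{a-1/2}(0,T)$.

**Lemma 4.** *Let $|\zeta|=\mu$ and $|\operatorname{Re}\zeta|\ge\mu/2$. Let $t_*$ be the left endpoint of $I$ if $\operatorname{Re}\zeta<0$, and the right endpoint otherwise. If $t_*=\infty$, take $c=0$ and read the condition $y(t_*)=c$ as boundedness. There is $\delta>0$ such that the following hold.*

*(a) The solution of $y'=\zeta y+f_0$, $y(t_*)=c$, denoted by $y^{\rm lin}$, satisfies $\|y^{\rm lin}\|_{X^p_\mu}\lesssim|c|+\|f_0\|_{Y^p_\mu}$ for $1\le p\le\infty$.*

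*(b) Let $p\in\{2,4\}$ and $|c|+\|f_0\|_{Y^p_\mu}+\|f_1\|^{1/2}_{Y^2_\mu}+\|f_2\|_{Y^p_\mu}\le\epsilon\le\delta$. Then Picard iteration converges to a solution of*
$$y'=\zeta y+f_0+f_1y+f_2y^2,\qquad y(t_*)=c.$$
*It is a smooth Lipschitz function of the coefficients, and*
$$\|y\|_{X^p_\mu}\lesssim\epsilon,\qquad\|y-y^{\rm lin}\|_{X^{4/3}_\mu}\lesssim\epsilon^3.$$
*If $I$ is compact, it is the only solution in $H^{1-\gamma}(I)$.*

*(c) For a matrix $W\in H^{-\gamma}(0,T)$, the problem $\Phi'=W\Phi$, $\Phi(0)=\mathrm{Id}$, has a unique solution in $H^{1-\gamma}$, which depends continuously on $W$. If $\|W\|_{Y^\infty_\mu}\le\delta$, then $\sup|\Phi|\le C^{1+\mu T}$.*

*Proof.* (a) Rescale to $\mu=1$. Duhamel's formula gives
$$\|y\|_{X(J_k)}\lesssim e^{-|k-t_*|/2}|c|+\sum_je^{-|k-j|/2}\|f_0\|_{Y(J_j)}.$$
Now apply Young's inequality.

(b) We have
$$\|f_1y+f_2y^2\|_{Y^{4/3}}\lesssim\|f_1\|_{Y^2}\|y\|_{X^4}+\|f_2\|_{Y^4}\|y\|_{X^4}^2,$$
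and a similar bound for differences. By (a), the iteration is a contraction on a ball of radius $C\epsilon$ in $X^p_\mu$. The difference $u$ of any two solutions satisfies $u'=fu$ with $f\in H^{-\gamma}$. So $e^{-\int f}u$ is constant, which gives uniqueness.

(c) By (2.3), the smallness condition holds for large $\mu$. Sum the Neumann series on each $J_k$ in turn. ∎

## 3. The Weyl function

From now on $\rho=|\lambda|$. Let $\lambda\in\Sigma$ and $\rho\ge\kappa\ge1$, with $\rho^{-\omega}\|f\|_{s,\kappa}$ small. Lemma 4(b) and (2.4) define the solution $m$ of (1.2), and
$$\|m\|_{X^2_\rho}\lesssim\rho^{-\omega}\|f\|_{s,\kappa}.\tag{3.1}$$
The Picard iterates are holomorphic in $\lambda$ and converge uniformly. So $m$ is continuous in $\lambda$, and holomorphic in the interior of its domain.

### Comparing two systems

For a traceless matrix $W$, consider the Riccati equations
$$m'=W_{12}+2W_{11}m-W_{21}m^2,\qquad\ell'=W_{21}-2W_{11}\ell-W_{12}\ell^2.\tag{3.2}$$
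They hold exactly when the vectors $(m,1)^{\mathsf T}e^{\int(W_{21}m-W_{11})}$ and $(1,\ell)^{\mathsf T}e^{\int(W_{12}\ell+W_{11})}$, respectively, solve $\psi'=W\psi$. The first equation is (1.2) when $W=U$, and is (G) when $W=V$, where
$$U=\begin{pmatrix}\lambda/2&-f\\-\sigma\bar f&-\lambda/2\end{pmatrix},\qquad V=i\begin{pmatrix}\lambda^2/2-\sigma|g|^2&-\lambda g-n\\-\sigma(\lambda\bar g-\bar n)&\sigma|g|^2-\lambda^2/2\end{pmatrix}.$$

Let $W^1,W^2$ be two matrices of type $U$, or two of type $V$ with the same $g$. Let $\Phi_1,\Phi_2$ be their fundamental matrices, and put $P=\Phi_1\Phi_2^{-1}$.

Apply Lemma 4(c) with $\mu=C(1+\rho)$ for type $U$, and with $\mu=C(1+\rho^2)$ for type $V$. Since $\det\Phi_j=1$, this shows that $P$ is entire in $\lambda$, of order at most $1$ and $2$ respectively.

With $S=\left(\begin{smallmatrix}0&1\\\sigma&0\end{smallmatrix}\right)$, both types satisfy $W(-\bar\lambda)=S\overline{W(\lambda)}S^{-1}$. Hence
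$$P(-\bar\lambda)=S\overline{P(\lambda)}S^{-1},\qquad\text{and so}\qquad P_{12}(-\bar\lambda)=\sigma\overline{P_{21}(\lambda)}.\tag{3.3}$$

Suppose that $m_j$ and $\ell_j$ solve (3.2) for $W^j$, with $m_1(0)=m_2(0)$ and $\ell_j(0)=0$. The diagonals of $W^1$ and $W^2$ agree, so
$$P\binom{m_2}1=e^\beta\binom{m_1}1,\qquad P\binom1{\ell_2}=e^\alpha\binom1{\ell_1},\tag{3.4}$$
where
$$\beta=\int_0^\cdot(W^1_{21}m_1-W^2_{21}m_2),\qquad\alpha=\int_0^\cdot(W^1_{12}\ell_1-W^2_{12}\ell_2).$$
The first identity in (3.4) does not require the $\ell_j$ to exist.

**Lemma 5.** *If $f_1,f_2\in H^s(\mathbb R_+)$ have the same Weyl function for all large $\lambda\in\Sigma$, then $f_1=f_2$.*

*Proof.* Work on $[0,x]$ with matrices of type $U$, and let $\lambda\to\infty$ along $\arg\lambda=\pm\pi/4$. By (3.1) and Lemma 4(b), $m_j$ and $\ell_j$ are $O(\rho^{-\omega})$ in $X^2_\rho$. By (2.2) and (2.4), $\alpha,\beta\to0$. So (3.4) gives $P(x,\lambda)\to\mathrm{Id}$.

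By (3.3), the same holds along $\arg\lambda=\pm3\pi/4$. The Phragmén–Lindelöf and Liouville theorems give $P\equiv\mathrm{Id}$. Since $x$ was arbitrary, $\Phi_1=\Phi_2$, and so $f_1=f_2$. ∎

### Identities for classical solutions

**Lemma 6.** *Let $q$ be a classical solution, and let $\lambda\in\Sigma$ be such that $\sup_t\|q(t)\|_{Y^2_\rho}$ is small. Then $m=m(x,\lambda;q(t))$ belongs to $C^1([0,T];H^1)$, and*
$$m_t=i\big[\lambda^2m-\lambda q-q_x-2\sigma|q|^2m+\sigma(\lambda\bar q-\bar q_x)m^2\big],\tag{3.5}$$
$$(\bar qm)_t=i\,\partial_x\big[(\lambda\bar q-\bar q_x)m-|q|^2\big].\tag{3.6}$$
*If $\lambda$ is real and $D=1-\sigma|m|^2$, then also*
$$\big(|m|^2/D\big)_t=2\,\partial_x\operatorname{Im}(q\bar m/D).\tag{3.7}$$

*Proof.* Since $q\in C^1_tL^2$, smooth dependence gives $m\in C^1_t(L^2\cap L^\infty)$. Then (1.2) gives $m\in C^1_tH^1$.

Let $\mathsf a(m)$ and $\mathsf b(m)$ be the quadratic polynomials on the right of (1.2), with $f=q$, and of (3.5). Comparing coefficients shows that the NLS equation is equivalent to
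$$\mathsf a_t+\mathsf a'\mathsf b=\mathsf b_x+\mathsf b'\mathsf a.$$
Here subscripts act on the coefficients, and primes denote $\partial_m$. Therefore $Z=m_t-\mathsf b(m)\in H^1$ satisfies $Z_x=(\lambda+2\sigma\bar qm)Z$. Since $\operatorname{Re}\lambda>0$ and $\bar qm\in L^1$, this forces $Z=0$, which is (3.5).

Identity (3.6) follows by substituting (1.1), (1.2) and (3.5). For real $\lambda$, equations (3.5) and (1.2) give
$$(|m|^2)_t=2D\operatorname{Im}(q_x\bar m)+2\lambda(1+\sigma|m|^2)\operatorname{Im}(q\bar m),$$
$$(m/D)_x=(1+\sigma|m|^2)(\lambda m/D^2-q/D).$$
Since $(|m|^2/D)_t=(|m|^2)_t/D^2$, these imply (3.7). ∎

## 4. A priori bounds and compactness

In this section $q$ is a classical solution and $n=q_x(0,\cdot)$. For $\kappa\ge1$ put
$$\mathcal R_\kappa=\sup_{t\le T}\|q(t)\|_{s,\kappa}+\|n\|_{a-1/2,\kappa^2}+\|g\|_{a,\kappa^2}.$$

**Lemma 7.** *Let $\rho\ge\kappa$, and suppose that $\epsilon=\rho^{-\omega}\mathcal R_\kappa$ is small. Let $(\lambda,t_*)$ be $(\rho e^{i\pi/4},0)$ or $(\rho e^{-i\pi/4},T)$. Then*
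$$\begin{aligned}\int\frac{|\hat q(T)|^2-|\hat q_0|^2}{\lambda-i\xi}\,d\xi={}&\int\frac{i(|\hat n|^2-\tau|\hat g|^2)+2\lambda\operatorname{Im}(\overline{\hat g}\,\hat n)}{\lambda^2-\tau}\,d\tau\\&-i\,\tilde q(t_*,\lambda)\int_0^T(\lambda\bar g-\bar n)e^{-\rho^2|t-t_*|}dt+O(\epsilon^4).\end{aligned}\tag{4.1}$$

*Proof.* Integrating (3.6) gives
$$\Big[\int_0^\infty\bar qm\,dx\Big]_0^T=i\int_0^T|g|^2dt-i\int_0^T(\lambda\bar g-\bar n)w\,dt.\tag{4.2}$$
The linearization of $m$ is $M=(\lambda-\partial_x)^{-1}q$. Lemma 4(b) gives $\|m-M\|_{X^2_\rho}\lesssim\epsilon^3$. Hence
$$\int\bar qm\,dx=\int\frac{|\hat q|^2}{\lambda-i\xi}d\xi+O(\epsilon^4),\qquad w(t_*)=\tilde q(t_*,\lambda)+O(\epsilon^3).$$

Next apply Lemma 4(b) to (G), with $\zeta=i\lambda^2=\mp\rho^2$ and $p=4$. Its hypotheses hold by (2.4) and (2.5). We obtain
$$w=w_0+\tilde q(t_*,\lambda)e^{-\rho^2|t-t_*|}+O_{X^{4/3}_{\rho^2}}(\epsilon^3),\qquad\widehat{w_0}=\frac{\lambda\hat g+\hat n}{\lambda^2-\tau}.\tag{4.3}$$
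Insert this in (4.2). The error contributes $O(\epsilon^4)$, because $\|\lambda\bar g-\bar n\|_{Y^4_{\rho^2}}\lesssim\epsilon$. Plancherel's theorem now gives (4.1). ∎

We will integrate (4.1) in $\rho$. For $K\ge\kappa$ put $\|F\|_*^2=\int_K^\infty\rho^{2s}|F(\rho)|^2d\rho$. With $\lambda=\rho e^{-i\pi/4}$, define
$$\mathcal A(f)=\int_K^\infty\!\rho^{2s}\!\int\frac{\operatorname{Re}\lambda\,|\hat f|^2}{|\lambda-i\xi|^2}\,d\xi\,d\rho\approx\|f\|_{s,K}^2,$$
$$\mathcal B(n)=\int_K^\infty\!\rho^{2s}\!\int\frac{\rho^2|\hat n|^2}{\rho^4+\tau^2}\,d\tau\,d\rho\approx\|n\|_{a-1/2,K^2}^2,$$
$$\Gamma_K(g)^2=\int(\kappa^2+|\tau|)^{1/2}(K^2+|\tau|)^s|\hat g|^2d\tau\lesssim\|g\|_{a,\kappa^2}^2.$$
The term containing $\tilde q$ in (4.1) is as large as the main terms, so the constants in the next lemma matter.

**Lemma 8.** *Let $t_*\in\{0,T\}$.*

*(a) $\big\|\int_0^Tne^{-\rho^2|t-t_*|}dt\big\|_*^2\le2\mathcal B(n)$.*

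*(b) $\big\|\rho\int_0^Tge^{-\rho^2|t-t_*|}dt\big\|_*\lesssim\Gamma_K(g)$.*

*(c) There is $\theta=\theta(s)<1$ such that $\|\tilde f(\rho e^{-i\pi/4})\|_*^2\le2\theta^2\mathcal A(f)$ for all $f\in H^s(\mathbb R_+)$.*

*Parts (a) and (b), and the equivalence for $\mathcal B$, also hold for $s=0$.*

*Proof.* (a) By time reflection we may take $t_*=T$. Call the integral $\nu$. The function $v=(\partial_t+\rho^2)^{-1}n$ equals $\nu e^{-\rho^2(t-T)}$ for $t>T$. So $|\nu|^2\le2\rho^2\|v\|_{L^2(\mathbb R)}^2$. Integrate in $\rho$.

(b) Put $z=\rho^2\ge K^2$ and $\eta=\kappa^2+|\tau|$, and let $F=\eta^{1/4}(K^2+|\tau|)^{s/2}|\hat g|$. Then $\|F\|_{L^2}=\Gamma_K(g)$. We must bound the $L^2(dz)$ norm of
$$z^a\Big|\int_0^Tge^{-z|t-t_*|}dt\Big|\lesssim z^a\int\frac{|\hat g|\,d\tau}{z+|\tau|}\lesssim\int z^a\eta^{-1/4}(z+\eta)^{-1-s/2}F\,d\tau.$$
The kernel is homogeneous of degree $-1$ in $(z,\eta)$, and $\int_0^\infty\eta^{-3/4}(1+\eta)^{-1-s/2}d\eta<\infty$. Schur's test applies.

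(c) Let $M_\rho=(\lambda-\partial_x)^{-1}f$ and $c(\rho)=M_\rho(0)=\tilde f(\lambda)$. For $x<0$ we have $M_\rho=c(\rho)e^{\lambda x}$. Therefore
$$\mathcal A(f)=\tfrac12\|c\|_*^2+\mathcal A_+,\qquad\mathcal A_+=\int_K^\infty\rho^{2s}\operatorname{Re}\lambda\,\|M_\rho\|_{L^2(\mathbb R_+)}^2d\rho.$$
It suffices to prove $\|c\|_*^2\lesssim\mathcal A_+$.

The function $y=M_\rho-M_{2\rho}$ has derivative $\lambda M_\rho-2\lambda M_{2\rho}$. The inequality $|y(0)|^2\le2\|y\|_{L^2(\mathbb R_+)}\|y'\|_{L^2(\mathbb R_+)}$ then gives $\|c-c(2\,\cdot)\|_*^2\lesssim\mathcal A_+$. A change of variables gives $\|c(2\,\cdot)\|_*\le2^{-\omega}\|c\|_*$. Since $\omega>0$, the claim follows. ∎

**Proposition 9.** *If $K\ge\kappa$ and $K^{-\omega}\mathcal R_\kappa$ is small, then*
$$\|q(T)\|_{s,K}^2+\|n\|_{a-1/2,K^2}^2\lesssim\|q_0\|_{s,K}^2+\mathcal R_\kappa\Gamma_K(g)+K^{-2\omega}\mathcal R_\kappa^4.\tag{4.4}$$
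*Moreover, without any smallness assumption, $\mathcal R_1$ is bounded in terms of $\|q_0\|_{H^s}+\|g\|_{H^a}$.*

*Proof.* Take $\lambda=\rho e^{-i\pi/4}$ in (4.1). Then
$$\operatorname{Re}\frac i{\lambda^2-\tau}=-\frac{\rho^2}{\rho^4+\tau^2}.$$
Take real parts and integrate against $\rho^{2s}d\rho$ over $(K,\infty)$. The terms containing $\hat g$ are bounded by a constant times
$$\int\Big(|\tau|(K^2+|\tau|)^{s-1/2}|\hat g|^2+(K^2+|\tau|)^s|\hat g||\hat n|\Big)d\tau\lesssim\mathcal R_\kappa\Gamma_K(g).$$
Lemma 8 controls the term containing $\tilde q$. We get
$$\mathcal A(q(T))+\mathcal B(n)\le\mathcal A(q_0)+2\theta\sqrt{\mathcal A(q(T))\mathcal B(n)}+C\mathcal R_\kappa\Gamma_K(g)+CK^{-2\omega}\mathcal R_\kappa^4.$$
Since $\theta<1$, this proves (4.4).

For the second assertion, let $E>0$ be an upper bound for $\|q_0\|_{s,\kappa}+\|g\|_{a,\kappa^2}$. Define
$$Q(t)=\sup_{t'\le t}\big(\|q(t')\|_{s,\kappa}+\|1_{(0,t')}n\|_{a-1/2,\kappa^2}\big).$$
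This function is continuous, and $Q(0)\le E$. Apply (4.4) with $K=\kappa$ on each interval $[0,t']$. As long as $\kappa^{-\omega}(Q+E)$ is small, we obtain
$$Q^2\lesssim E^2+EQ+\kappa^{-2\omega}(Q+E)^4.$$
A continuity argument gives $\delta_0>0$ such that $\kappa^{-\omega}E\le\delta_0$ implies $Q(T)\lesssim E$. Now
$$\kappa^{-\omega}\big(\|q_0\|_{s,\kappa}+\|g\|_{a,\kappa^2}\big)\le\kappa^{-\omega}\big(\|q_0\|_{s,1}+\|g\|_{a,1}\big)+\|g\|_{L^2}.$$
So if $\|g\|_{L^2}\le\delta_0/2$, we can choose $\kappa$ in terms of the norms of the data, and this bounds $\mathcal R_1$.

In general, divide $[0,T]$ into at most $1+4\delta_0^{-2}\|g\|_{L^2}^2$ intervals on which $\|g\|_{L^2}\le\delta_0/2$, and iterate. ∎

**Proposition 10.** *Consider a family of classical solutions whose data form a precompact subset of $\mathcal D^s$. Then the set of all their values $q(t)$, $0\le t\le T$, is precompact in $H^s(\mathbb R_+)$. The set of their traces $n$ is precompact in $H^{a-1/2}(0,T)$.*

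*Proof.* Constants in this proof may depend on the family.

*High frequencies.* By Proposition 9, $\mathcal R_1$ is uniformly bounded. So (4.4) applies on every $[0,t]$, with $\kappa=1$ and $K$ large.

The seminorms $\|\cdot\|_{s,K}$ on $H^s$ and $\Gamma_K$ on $H^a$ are uniformly bounded and tend to zero pointwise as $K\to\infty$. They therefore tend to zero uniformly on precompact sets. The functions $1_{(0,t)}g$ form a precompact set in $H^a$. Hence, uniformly over the family,
$$\sup_t\|q(t)\|_{s,K}+\|n\|_{a-1/2,K^2}\to0\qquad(K\to\infty).\tag{4.5}$$
This says that the high-frequency tails are uniformly small. The traces $n$ are supported in $[0,T]$, so they form a precompact set.

*Large $x$.* Fix a real $\lambda$ so large that $\|m\|_{X^2_\rho}$ is small throughout the family. Then $|m|\le\frac12$, and $m/D$ is bounded in $X^2_\rho$ by a Neumann series.

Let $\phi\ge0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\phi_R=\phi(\cdot/R)$. By (3.7) and (2.2),
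$$\Big|\frac d{dt}\int\phi_R\frac{|m|^2}D\,dx\Big|\lesssim\|\phi_R'\|_{X^\infty_\rho}\|q\|_{Y^2_\rho}\|m/D\|_{X^2_\rho}\lesssim\frac1R.$$
At $t=0$ the functions $m$ form a precompact set in $L^2$. So $\sup_t\|m\|_{L^2(x>2R)}\to0$ uniformly as $R\to\infty$.

*Conclusion.* The functions $m$ are also bounded in $H^{1-\gamma}$. By Rellich's theorem they form a precompact set in $H^{1-\gamma'}$ for $\gamma<\gamma'<\frac12$. Solving (1.2) for the potential gives
$$q=\frac{F+\sigma m^2\bar F}{1-|m|^4},\qquad F=\lambda m-m_x.$$
Hence the values $q(t)$ form a precompact set in $H^{-\gamma'}$. By (4.5), this set is precompact in $H^s$. ∎

## 5. The global relation determines the solution

**Proposition 11.** *Two Weyl solutions $(q_1,n_1)$ and $(q_2,n_2)$ with the same data coincide.*

*Proof.* Let $w_1,w_2$ be their Weyl functions, and form $P(t,\lambda)$ from the two matrices of type $V$. If $n_1=n_2$ on $(0,t_0)$, then $P=\mathrm{Id}$ on $[0,t_0]$. By (3.4) and Lemma 5, $q_1=q_2$ on $[0,t_0]$, and we can restart at $t_0$. Also, no nonzero element of $H^{-\gamma}$ is supported at a point. It therefore suffices to prove that
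$$h:=1_{(0,T)}(n_1-n_2)$$
vanishes when $T$ is small enough.

**Step 0: notation.** Write $X=X^2_{\rho^2}$ and $Y=Y^2_{\rho^2}$, on the interval $[0,T]$. Let $\epsilon>0$ be a small constant, to be fixed in terms of $s$ and $\gamma$.

By (2.4), (2.5) and (3.1), there are $\kappa\ge1$ and $T_0\in(0,\kappa^{-2}]$ with the following property. For $T\le T_0$ and $\lambda\in\Sigma$ with $\rho\ge\kappa$, the relation (G) holds for both solutions, and
$$\|\rho g\|_Y+\|n_j\|_Y+\big\||g|^2\big\|_Y^{1/2}+\sup_t|w_j|\le\epsilon.\tag{5.1}$$
Implicit constants below do not depend on $\epsilon$, $\kappa$ or $T$. Constants $C_\kappa$ may depend on $\epsilon$, $\kappa$ and the two solutions, but not on $T$.

Let $\Lambda_\varphi=\{\rho e^{i\varphi}:\rho\ge\kappa\}$.

- We call $\Lambda_{\pi/4}$ and $\Lambda_{\pi/3}$ the *forward rays*. On them $\operatorname{Re}(i\lambda^2)\le-\rho^2/2$.
- We call $\Lambda_{-\pi/6}$ and $\Lambda_{-\pi/3}$ the *backward rays*. On them $\operatorname{Re}(i\lambda^2)\ge\rho^2/2$.

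Put $u=w_1-w_2$, so that $u(0,\lambda)=0$. Define
$$N=\sup_{\rho\ge\kappa}\rho^\omega\Big(\|h\|_Y+|u(T,\rho e^{-i\pi/6})|+|u(T,\rho e^{-i\pi/3})|\Big).$$
This is finite by (2.4) and (3.1). We write $y=\mathcal O(B)$ on a ray if, on that ray,
$$\|y(\cdot,\lambda)\|_{L^p(0,T)}\lesssim B\rho^{-\omega-2/p}\quad\text{for }p=2\text{ and }p=\infty.$$
By (2.2), this follows from $\|y\|_X\lesssim B\rho^{-\omega}$. Finally, let
$$L(t,\lambda)=-i\int_0^te^{i\lambda^2(t-t')}h(t')\,dt'.$$
This function is even in $\lambda$.

**Step 1: estimates for $u$.** On all four rays, Lemma 4(b) and (5.1) give $\|w_j\|_X\lesssim\epsilon$. Subtracting the two copies of (G) gives
$$u_t=i\lambda^2u-ih+i\sigma\big[(\lambda\bar g-\bar n_2)(w_1+w_2)-2|g|^2\big]u-i\sigma\bar hw_1^2.$$
The last two terms have $Y$ norm $\lesssim\epsilon^2(\|u\|_X+\|h\|_Y)$. Lemma 4(a) therefore gives $\|u\|_X\lesssim N\rho^{-\omega}$ on all four rays. It also gives
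$$u-L=\mathcal O(\epsilon^2N)\quad\text{on the forward rays.}\tag{5.2}$$

**Step 2: estimates for $P$.** Let $\lambda$ lie on a backward ray. Lemma 4(b), with $\zeta=-i\lambda^2$, gives solutions $\ell_j$ of the second equation in (3.2) with $\ell_j(0)=0$ and $\|\ell_j\|_X\lesssim\epsilon$. Their difference $v=\ell_1-\ell_2$ satisfies
$$v_t=-i\lambda^2v+i\sigma\bar h+i\big[(\lambda g+n_2)(\ell_1+\ell_2)+2\sigma|g|^2\big]v+ih\ell_1^2.$$
As in Step 1,
$$\|v\|_X\lesssim N\rho^{-\omega},\qquad\sigma\overline{v(\lambda)}-L(-\bar\lambda)=\mathcal O(\epsilon^2N).\tag{5.3}$$
By (2.2), the exponents in (3.4) satisfy
$$\sup_t(|\alpha|+|\beta|)\lesssim\min(\epsilon^2,\epsilon N\rho^{-\omega}).$$
Solving (3.4) for $P$ gives
$$P_{12}-u=\frac{w_1(e^\beta-1)-w_2(e^\alpha-1)+uw_2\ell_2}{1-w_2\ell_2},$$
$$P_{21}-v=\frac{\ell_1(e^\alpha-1)-\ell_2(e^\beta-1)+vw_2\ell_2}{1-w_2\ell_2}.$$
The functions $w_j$ and $\ell_j$ have $L^p$ norm $\lesssim\epsilon\rho^{-2/p}$ for $p=2,\infty$. Hence
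$$P_{12}-u=\mathcal O(\epsilon^2N),\quad P_{21}-v=\mathcal O(\epsilon^2N)\quad\text{on the backward rays.}\tag{5.4}$$

The map $\lambda\mapsto-\bar\lambda$ takes $\Lambda_{-\pi/3}$ to $\Lambda_{-2\pi/3}$. So (3.3), (5.3) and (5.4) give $P_{12}-L=\mathcal O(\epsilon^2N)$ on $\Lambda_{-2\pi/3}$. Since $L$ is even, comparison with (5.2) yields
$$P_{12}(-\lambda)-u(\lambda)=\mathcal O(\epsilon^2N)\quad\text{on }\Lambda_{\pi/3}.\tag{5.5}$$
The leading contribution of the unknown boundary value $h$ has cancelled in (5.5).

These estimates also show that $\lambda^\omega P_{12}(t,\lambda)$ is bounded on the rays with arguments $-2\pi/3$, $-\pi/3$ and $-\pi/6$. Consecutive rays make an angle less than $\pi/2$, and $P$ has order at most $2$. By Phragmén–Lindelöf,
$$P_{12}(t,\lambda)\to0\quad\text{as }\lambda\to\infty,\text{ uniformly for }-\tfrac{2\pi}3\le\arg\lambda\le-\tfrac\pi6.\tag{5.6}$$

**Step 3: bounded $\lambda$.** We have
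$$\Phi_2^{-1}\Phi_1-\mathrm{Id}=\int_0^t\Phi_2^{-1}(V^1-V^2)\Phi_1\,dt'.$$
The nonzero entries of $V^1-V^2$ are $-ih$ and $i\sigma\bar h$. By Lemma 4(c), the $\Phi_j$ are bounded in $H^{1-\gamma}(0,T_0)$ for $|\lambda|\le2\kappa$. The first identity in (3.4) gives $|u|\lesssim|P-\mathrm{Id}|$. Therefore
$$\sup_t|P-\mathrm{Id}|\le C_\kappa\|h\|_{H^{-\gamma}},\qquad\sup_t|u|\le C_\kappa\|h\|_{H^{-\gamma}}.\tag{5.7}$$
The first bound holds for $|\lambda|\le2\kappa$, and the second for $\lambda\in\Sigma$ with $\kappa\le\rho\le2\kappa$.

**Step 4: the contour integral.** For $\vartheta\in\{-\pi/6,-\pi/3\}$ put
$$\Omega_1=\{|\zeta|>\kappa,\ \vartheta<\arg\zeta<\tfrac\pi3\},\qquad\Omega_2=\{|\zeta|>\kappa,\ -\tfrac{2\pi}3<\arg\zeta<\vartheta\}.$$
Let $F=u$ on $\Omega_1$ and $F=P_{12}$ on $\Omega_2$. By (3.1) and (5.6), $F$ tends to zero at infinity.

The two regions lie in a half-plane. So if $\lambda$ belongs to one of them, $-\lambda$ lies outside both closures. Cauchy's theorem gives
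$$F(t,\lambda)=\frac1{\pi i}\sum_{j=1}^2\int_{\partial\Omega_j}\frac{\zeta F(t,\zeta)}{\zeta^2-\lambda^2}\,d\zeta.$$
The contour has three parts.

- The ray $\Lambda_\vartheta$ is traversed twice, in opposite directions. Only $u-P_{12}$ remains, and (5.4) applies.
- The ray $\Lambda_{\pi/3}$ is traversed inwards and $\Lambda_{-2\pi/3}$ outwards. The form $\zeta\,d\zeta/(\zeta^2-\lambda^2)$ is invariant under $\zeta\mapsto-\zeta$. Only $P_{12}(-\zeta)-u(\zeta)$ remains, and (5.5) applies.
- On the arcs $|\zeta|=\kappa$, (5.7) applies.

Suppose that $\rho\ge2\kappa$ and $\arg\lambda\in\{\pi/4,-\pi/6,-\pi/3\}\setminus\{\vartheta\}$. Then $|\zeta^2-\lambda^2|\gtrsim|\zeta|^2+\rho^2$ on the contour. For $p=2,\infty$ we have $0<\omega+2/p<2$, so Minkowski's inequality gives
$$\|F(\cdot,\lambda)\|_{L^p}\lesssim\epsilon^2N\int_0^\infty\frac{r^{1-\omega-2/p}}{r^2+\rho^2}\,dr+\frac{C_\kappa\|h\|_{H^{-\gamma}}}{\rho^2}\lesssim B\rho^{-\omega-2/p},$$
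where
$$B=\epsilon^2N+C_\kappa\|h\|_{H^{-\gamma}}.$$
Use $\vartheta=-\pi/3$ for the rays $\Lambda_{\pi/4}$ and $\Lambda_{-\pi/6}$. Use $\vartheta=-\pi/6$, together with (5.4), for $\Lambda_{-\pi/3}$. Use (5.7) when $\rho\le2\kappa$. We conclude that
$$u=\mathcal O(B)\quad\text{on }\Lambda_{\pi/4},\ \Lambda_{-\pi/6}\text{ and }\Lambda_{-\pi/3}.\tag{5.8}$$

**Step 5: conclusion.** By (5.2) and (5.8), $L=\mathcal O(B)$ on $\Lambda_{\pi/4}$. On that ray $L=-i(\partial_t+\rho^2)^{-1}h$, so
$$\int\frac{|\hat h|^2}{\rho^4+\tau^2}\,d\tau=\|L\|_{L^2(0,T)}^2+\frac{|L(T)|^2}{2\rho^2}\lesssim B^2\rho^{-2\omega-2}.$$
By (2.3),
$$\|h\|_Y^2\approx\rho^{4\gamma-2}\int_\rho^\infty r^{3-4\gamma}\int\frac{|\hat h|^2}{r^4+\tau^2}\,d\tau\,dr\lesssim B^2\rho^{-2\omega}.$$
The $r$ integral converges because $2\gamma+\omega>1$, by (2.1).

Together with (5.8), this shows that $N\lesssim\epsilon^2N+C_\kappa\|h\|_{H^{-\gamma}}$. Fix $\epsilon$ small enough to absorb the first term. Then $N\le C_\kappa\|h\|_{H^{-\gamma}}$.

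Finally, take $\rho=T^{-1/2}\ge\kappa$. Then $h(\cdot/\rho^2)$ is supported in $[0,1]$. For such distributions the $\dot H^{-\gamma}$ and $H^{-\gamma}$ norms are equivalent, since $\gamma<\frac12$. Rescaling gives
$$\|h\|_{H^{-\gamma}}\lesssim\rho^{1-2\gamma}\|h\|_Y\le\rho^{1-2\gamma-\omega}N\le C_\kappa T^{(2\gamma+\omega-1)/2}\|h\|_{H^{-\gamma}}.$$
For small $T$ this forces $h=0$. ∎

## 6. Proof of Theorem 1

Uniqueness is Proposition 11. For existence, let test data $(q_0^k,g^k)$ converge to $(q_0,g)$ in $\mathcal D^s$. Let $(q^k,n^k)$ be the classical solutions and $w^k$ their Weyl functions.

By Proposition 10, all the $q^k(t)$ lie in a compact set $\mathcal K\subset H^s(\mathbb R_+)$. Along a subsequence, $n^k\to n$ in $H^{a-1/2}$. Choose $\kappa$ so that the Weyl functions of all elements of $\mathcal K$ are defined and bounded by $1$ on $\Sigma_\kappa=\Sigma\cap\{\rho\ge\kappa\}$.

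*Convergence of the Weyl functions.* Fix $\lambda\in\Sigma_\kappa$. The matrices $V^k$ converge to $V$ in $H^{a-1/2}$. By Lemma 4(c), the vectors
$$\psi^k=\Phi^k\,(w^k(0),1)^{\mathsf T}$$
converge in $H^{1-\gamma}$ to a nowhere vanishing solution $\psi$ of $\psi'=V\psi$.

We have $\psi_1^k=w^k\psi_2^k$ and $|w^k|\le1$. So $|\psi_1|\le|\psi_2|$, and $\psi_2$ has no zeros. Therefore $w^k\to w:=\psi_1/\psi_2$ uniformly in $t$. The limit solves (G), and (G) then gives $w\in H^{a+1/2}$.

*Convergence of the solutions.* Let $(\lambda_j)$ be dense in $\Sigma_\kappa$. By Lemma 5,
$$d(f_1,f_2)=\sum_j2^{-j}|m(0,\lambda_j;f_1)-m(0,\lambda_j;f_2)|$$
is a metric on $\mathcal K$. It is continuous for the $H^s$ topology and $\mathcal K$ is compact, so it is uniformly equivalent to the $H^s$ metric.

The previous step shows that $\sup_td(q^k(t),q^l(t))\to0$ as $k,l\to\infty$. Hence $q^k$ converges in $C([0,T];H^s)$ to some $q$, whose Weyl function is $w$. Thus $(q,n)$ is a Weyl solution.

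*Continuity.* The argument applies to every subsequence, and the limit is unique. So the whole sequence converges.

Now take any convergent sequence in $\mathcal D^s$. Approximate its $k$-th term by test data, so that both the data and the solutions differ by less than $1/k$. Applying the result just proved to these test data gives continuity. The bound of Proposition 9 passes to the limit. ∎

**Remark.** The boundary condition can be read off from $q$. The derivation of (4.3) uses only (1.2) and (G), so it applies to Weyl solutions. Together with (2.2), (2.4) and Lemma 4(a), it gives
$$\lambda w=\rho^2(\partial_t+\rho^2)^{-1}g+O_{L^2}(\rho^{-\omega})\qquad(\lambda=\rho e^{i\pi/4}).$$
Hence $\lambda w(\cdot,\lambda)\to g$ in $L^2(0,T)$ along this ray.

## 7. Proofs of Theorem 2 and Proposition 3

**Proof of Theorem 2.** Constants here may depend on $T$ and on a bound for the data in $\mathcal D^0$.

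*The $L^2$ bound.* Let $q$ be a classical solution. Apply Proposition 9 and Lemma 7 with the index $-\frac18$, for which $\omega=\frac38$. This gives a constant $K$ such that (4.1) holds for $\rho\ge K$, with error $O(\rho^{-3/2})$.

Subtract the real part of (4.1) at $\rho e^{-i\pi/4}$ from its real part at $\rho e^{i\pi/4}$. The terms containing $\operatorname{Im}(\overline{\hat g}\hat n)$ cancel. We obtain
$$\int\frac{2\rho^2\xi}{\rho^4+\xi^4}\big(|\hat q(T)|^2-|\hat q_0|^2\big)d\xi=\int\frac{2\rho^2(|\hat n|^2-\tau|\hat g|^2)}{\rho^4+\tau^2}\,d\tau+\mathcal E(\rho)+O(\rho^{-3/2}),$$
where $\mathcal E$ collects the two terms containing $\tilde q$.

Integrate over $\rho\ge K$. The multiplier on the left integrates to a bounded function of $\xi$. The $L^2$ boundedness of the Laplace transform and Lemma 8(a),(b) with $s=0$ give
$$\int_K^\infty|\mathcal E|\,d\rho\lesssim(1+\|q(T)\|_{L^2})(1+\|n\|_{H^{-1/4}}).$$
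It follows that $\|n\|_{H^{-1/4}}\lesssim1+\|q(T)\|_{L^2}$. The mass identity now gives
$$\|q(T)\|_{L^2}^2=\|q_0\|_{L^2}^2+2\operatorname{Im}\int_0^T\bar gn\,dt\lesssim1+\|q(T)\|_{L^2}.$$
The same argument works on each $[0,t]$. So $\sup_t\|q(t)\|_{L^2}\lesssim1$.

*Higher regularity and differences.* Take test data. Let $b$ solve the linear Schrödinger equation on the half-line, with zero initial data and boundary value $g$. The boundary Strichartz estimates of Holmer [Ho, Lemma 6.3] give
$$\|b\|_{L^\infty_tH^r}+\|b\|_{L^6_{t,x}}\lesssim\|g\|_{H^{(2r+1)/4}}\qquad(0\le r<\tfrac12).$$

The odd extension of $q-b$ solves the Schrödinger equation on $\mathbb R$, forced by the odd extension of $2\sigma|q|^2q$. On $I=[t_0,t_1]$, the fractional Leibniz rule gives
$$\|f_1f_2f_3\|_{L^{6/5}(I;H^{r,6/5})}\lesssim|I|^{1/2}\sum_j\|f_j\|_{L^\infty H^r}\prod_{l\ne j}\|f_l\|_{L^6_{t,x}}.$$
Let $Z^r=L^\infty(I;H^r)\cap L^6(I\times\mathbb R_+)$. The Strichartz estimates on $\mathbb R$ now yield
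$$\|q\|_{Z^r}\lesssim\|q(t_0)\|_{H^r}+\|g\|_{H^{(2r+1)/4}}+|I|^{1/2}\|q\|_{Z^0}^2\|q\|_{Z^r}.$$
For $r=0$, the $L^2$ bound and a continuity argument bound $\|q\|_{Z^0}$ on all intervals of some fixed length. For $r=s$ the inequality is then linear in $\|q\|_{Z^s}$. Iterating over short intervals bounds that norm on $[0,T]$.

For two solutions, the same estimates give
$$\|q_1-q_2\|_{Z^s}\lesssim\|(q_1-q_2)(t_0)\|_{H^s}+\|g_1-g_2\|_{H^a}+|I|^{1/2}\big(\|q_1\|_{Z^s}+\|q_2\|_{Z^s}\big)^2\|q_1-q_2\|_{Z^s}.$$
Another iteration gives the Lipschitz bound on bounded sets of test data, and the map extends by density. By Theorem 1, the extension is the Weyl solution. In particular it agrees with every classical solution. ∎

**Proof of Proposition 3.** Let $s\le-\frac12$ and $0<\epsilon<T$. By Kishimoto's norm inflation theorem [Ki, Theorem 1.1], there are an $H^\infty$ solution $v$ of the cubic NLS on $\mathbb R$ and a time $t_\epsilon\in(0,\epsilon)$ with
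$$\|v(0)\|_{H^s}<\epsilon,\qquad\|v(t_\epsilon)\|_{H^s}>\epsilon^{-1}.$$
Smooth solutions on $\mathbb R$ are global. So $q^R(x,t)=v(x-R,t)$, restricted to $x>0$, is a classical solution of (1.1) on $[0,T]$.

As $R\to\infty$, its boundary value $v(-R,\cdot)$ tends to $0$ in every $C^k[0,T]$. Also $\|q^R(t)\|_{H^s(\mathbb R_+)}\to\|v(t)\|_{H^s(\mathbb R)}$ for each $t$, in the restriction norm. Arbitrarily small data therefore produce arbitrarily large solutions. ∎

## References

[AMÖ] A. Alkın, D. Mantzavinos, T. Özsarı, *Local well-posedness of the higher-order nonlinear Schrödinger equation on the half-line: single boundary condition case*, Stud. Appl. Math. 152 (2024); arXiv:2305.18202.

[Be] C. Bennewitz, *A proof of the local Borg–Marchenko theorem*, Comm. Math. Phys. 218 (2001).

[BFS] A. Boutet de Monvel, A. S. Fokas, D. Shepelsky, *Analysis of the global relation for the nonlinear Schrödinger equation on the half-line*, Lett. Math. Phys. 65 (2003).

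[BSZ] J. L. Bona, S.-M. Sun, B.-Y. Zhang, *Nonhomogeneous boundary-value problems for one-dimensional nonlinear Schrödinger equations*, J. Math. Pures Appl. 109 (2018).

[CB] R. Carroll, Q. Bu, *Solution of the forced nonlinear Schrödinger (NLS) equation using PDE techniques*, Appl. Anal. 41 (1991).

[CCT] M. Christ, J. Colliander, T. Tao, *Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations*, Amer. J. Math. 125 (2003).

[ET] M. B. Erdoğan, N. Tzirakis, *Regularity properties of the cubic nonlinear Schrödinger equation on the half line*, J. Funct. Anal. 271 (2016).

[FHM] A. S. Fokas, A. A. Himonas, D. Mantzavinos, *The nonlinear Schrödinger equation on the half-line*, Trans. Amer. Math. Soc. 369 (2017).

[FIS] A. S. Fokas, A. R. Its, L.-Y. Sung, *The nonlinear Schrödinger equation on the half-line*, Nonlinearity 18 (2005).

[FL] A. S. Fokas, J. Lenells, *The unified method: I. Non-linearizable problems on the half-line*, J. Phys. A 45 (2012).

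[FLL] E. Fan, Y. Li, X. Liu, *Local and global well-posedness for the nonlinear Schrödinger equation with nonhomogeneous boundary conditions*, arXiv:2606.03064.

[HKV] B. Harrop-Griffiths, R. Killip, M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi 12 (2024).

[Ho] J. Holmer, *The initial-boundary-value problem for the 1D nonlinear Schrödinger equation on the half-line*, Differential Integral Equations 18 (2005); arXiv:math/0602152.

[Ki] N. Kishimoto, *A remark on norm inflation for nonlinear Schrödinger equations*, Commun. Pure Appl. Anal. 18 (2019); arXiv:1806.10066.

[KPV] C. E. Kenig, G. Ponce, L. Vega, *On the ill-posedness of some canonical dispersive equations*, Duke Math. J. 106 (2001).

[KT] H. Koch, D. Tataru, *Conserved energies for the cubic nonlinear Schrödinger equation in one dimension*, Duke Math. J. 167 (2018).

[KVZ] R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).

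[Sa] A. L. Sakhnovich, *Evolution of Weyl functions and initial-boundary value problems*, arXiv:1507.08796.
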